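\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Parabolic flows in periodic and quasi-periodic media]{Convergence of semilinear parabolic flows in periodic and quasi-periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Simon's convergence theorem for analytic gradient flows to non-negative solutions of reaction-diffusion equations in periodic media on the whole of $\R^n$. If the zero state is linearly stable, a bounded solution whose datum vanishes at infinity either spreads or converges uniformly to a single steady state. The steady states are not assumed to be symmetric, unique, isolated or non-degenerate. The proof rests on a one-sided \L ojasiewicz inequality that holds near any sum of distant positive steady states. In analytic quasi-periodic media, with arbitrary frequencies, we use o-minimality to show that a solution which does not split cannot drift to infinity, and converges.
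\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
We study the behavior as $t\to\infty$ of non-negative solutions of
\begin{equation}\label{flow}
\begin{cases}
\partial_t u=\dv(A(x)\nabla u)-V(x)u+g(x,u)&\text{in }(0,\infty)\times\R^n,\\
u(0,\cdot)=u_0 .
\end{cases}
\end{equation}
This is the $L^2$-gradient flow of
\[
J(v)=\int_{\R^n}\frac12A\nabla v\cdot\nabla v+\frac12Vv^2-G(x,v),\qquad G(x,s)=\int_0^sg(x,r)\,dr .
\]
For some $\beta\in(0,1)$ we assume the following.
\begin{enumerate}
\item[(H1)] $A\in C^{1,\beta}(\R^n)$ is symmetric and uniformly elliptic, $V\in C^{0,\beta}(\R^n)$, and $V\ge V_0>0$.
\item[(H2)] $g(x,0)=0$, and for every $R>0$ there are $r\in(0,1)$ and $C$ such that, for each $s\in(0,R]$, the function $g(x,\cdot)$ extends holomorphically to the disc $|\zeta-s|<rs$, where it satisfies $\|g(\cdot,\zeta)\|_{C^{0,\beta}(\R^n)}\le Cs^{1+\beta}$.
\end{enumerate}
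The main example is
\begin{equation}\label{powers}
g(x,s)=\sum_{l=1}^La_l(x)s^{p_l},\qquad 1<p_1<\dots<p_L,
\end{equation}
with real exponents and H\"older coefficients of any sign. It includes the heterogeneous bistable cubic. We fix $\delta_0>0$ such that $|g(x,s)|\le V_0s/2$ for $0\le s\le\delta_0$. A \emph{bubble} is a positive steady state of \eqref{flow} that tends to zero at infinity.

On a compact manifold, bounded solutions of analytic gradient flows of this kind converge, by the theorem of Simon \cite{Si}. On $\R^n$ the orbit need not be precompact. When the coefficients are periodic and the solution is bounded in $W^{1,2}\cap L^\infty$, concentration-compactness only gives times $t_k\to\infty$, bubbles $\xi_i$ and points $z^i_k\in\Z^n$ with
\begin{equation}\label{bubbling}
\Big\|u(t_k)-\sum_{i=1}^M\xi_i(\cdot-z_k^i)\Big\|_{L^2}\to0,\qquad |z_k^i-z_k^j|\to\infty\quad(i\ne j).
\end{equation}
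This leaves three obstructions to convergence. The solution might split into several bubbles, a single bubble might drift to infinity, or its shape might oscillate forever.

For constant coefficients, Feireisl \cite{Fe} asked whether splitting can occur. Restrepo \cite{Re} recently excluded it when the bubble is unique and non-degenerate up to translations and the nonlinearity satisfies two further sign conditions. His result covers \eqref{powers} with constant $a_l\ge0$, $n\ge3$ and $p_L<\frac n{n-2}$. Our main theorem removes all three obstructions in every periodic medium, with no information on the steady states.

\begin{theorem}\label{main}
Let $n\ge1$, assume {\rm(H1)} and {\rm(H2)}, and let $A$, $V$, $g$ be $\Z^n$-periodic in $x$. Let $u_0\ge0$ be bounded, and suppose that $u_0$ tends to zero at infinity or belongs to $L^q(\R^n)$ for some $q\in[1,\infty)$. If the solution $u$ of \eqref{flow} is global and bounded, then either it spreads, in the sense that
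\begin{equation}\label{spread}
\lim_{t\to\infty}\big|\{x:u(t,x)>\delta_0\}\big|=\infty,
\end{equation}
or there is a steady state $\xi$, equal to zero or to a bubble, such that
\begin{equation}\label{conv}
\|u(t)-\xi\|_{C^2(\R^n)}\le Ct^{-1/C}\qquad\text{for }t\ge1 .
\end{equation}
If $u_0\in L^2(\R^n)$, the bound \eqref{conv} also holds in $W^{2,2}(\R^n)$.
\end{theorem}

For focusing subcritical powers, boundedness is automatic and spreading is impossible.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, let $g$ be given by \eqref{powers} with $a_l\ge0$, $\min a_L>0$ and $(n-2)p_L<n+2$. Then every global solution satisfies \eqref{conv}. Moreover, if $u_0\not\equiv0$, there is $\lambda_*\in(0,\infty)$ such that the solution with datum $\lambda u_0$ tends to zero for $0\le\lambda<\lambda_*$, converges to a bubble for $\lambda=\lambda_*$, and blows up in finite time for $\lambda>\lambda_*$.
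\end{corollary}

\begin{remark}[Earlier results]
With constant coefficients and compactly supported data, convergence was proved in \cite{FP,CPE} for power-like nonlinearities and in \cite{BJP} for general ones; see \cite{CJ,FoP} for asymptotically autonomous equations. There the solution is confined by comparison and reflection arguments. In one dimension, general data can be treated by counting zeros \cite{MP}. A periodic medium in dimension $n\ge2$ admits neither reflections nor zero counting. I know of no earlier general convergence theorem in that setting, even for compactly supported data.

The set of steady states is also far more complicated in a periodic medium. It typically contains solutions with any number of arbitrarily distant peaks \cite{CZR}, and then it is not compact modulo translations even at bounded energy. The limit in \eqref{conv} may be one of these solutions.
\end{remark}

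\begin{remark}[On the hypotheses and the rate]\label{rate}
When $g$ depends on $x$ and is merely smooth, bounded solutions can fail to converge even on bounded domains \cite{PS}. This is why we assume analyticity, although (H2) does not require it at $s=0$.

The rate in \eqref{conv} is exponential if the linearized operator at $\xi$ has trivial kernel. It is also exponential if the equation does not depend on $x$ and that kernel is spanned by the $\partial_j\xi$. Since the ground state in \cite[Theorem 1.1]{Re} has the latter property, the convergence statements of that theorem are recovered.
\end{remark}

\subsection{Extension to quasi-periodic media}
Let $V>0$ and $a_1,\dots,a_L$ be real-analytic functions on $\T^N=\R^N/\Z^N$, let $\Omega:\R^n\to\R^N$ be any linear map, and consider
\begin{equation}\label{qp}
\partial_tu=\Delta u-V(\Omega x)u+\sum_{l=1}^La_l(\Omega x)u^{p_l},\qquad p_l>1 .
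\end{equation}
A moving bubble now meets a continuum of different environments, and it might keep finding ones of slightly lower energy. Recurrence of the medium does not by itself prevent this, since an almost periodic function of two variables may have no local minimum \cite{Sp}. We show that analyticity does prevent it.

\begin{theorem}\label{thmqp}
Assume that $V$ is constant or that all $p_l$ are integers. Let $u\ge0$ be a bounded global solution of \eqref{qp} with $u_0\in L^2(\R^n)$. Suppose that $\{u(t,\cdot+x(t)):t\ge1\}$ is relatively compact in $L^2(\R^n)$ for some choice of points $x(t)\in\R^n$. Then $u(t)$ itself converges in $W^{2,2}(\R^n)\cap C^2(\R^n)$ to zero or to a bubble.
\end{theorem}

No arithmetic condition is placed on $\Omega$. This result is less complete than Theorem \ref{main}. It excludes drift and oscillation, while the absence of splitting is a hypothesis. I do not know whether splitting can occur for \eqref{qp}.

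\subsection{Strategy of the proof}
The energy decreases to its limit, so Simon's argument needs only an \emph{upper} bound on the energy deficit. For $v\ge0$ close to a sum of distant bubbles we prove
\begin{equation}\label{key0}
J(v)-\sum_{i=1}^MJ(\xi_i)+\frac IC\le C\|\nabla J(v)\|_{L^2}^{\sigma},\qquad\sigma>1,
\end{equation}
where $I$ measures the interaction of the bubbles. The constants do not depend on their positions. Positive bubbles attract, which lowers the energy by a multiple of $I$. We show that every error, including the one caused by degenerate directions, is bounded by a power of $I$ greater than one.

One-sided inequalities that exploit the attraction of bubbles go back to Brendle's work on the Yamabe flow \cite{Br}. The proof in \cite{Re} is also based on an upper bound for the energy deficit, with $\sigma=2$, and the sign of the interaction plays a similar role for damped waves in \cite{CMYZ}. These works rely on the precise form of the bubbles that move apart, or of their tails. Here we compare all tails with one Green potential, and we obtain the sign of the interaction from an identity for the pointwise minimum of two functions. Degenerate directions are handled by a finite-dimensional reduction, as in \cite{Si,Ch}. The singularity of $g$ at zero is handled by a weighted space, as in \cite{FS} for bounded domains.

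In a quasi-periodic medium the reduced energy depends on a phase $\theta\in\T^N$, and \L ojasiewicz inequalities are not uniform in parameters. We show instead that whenever the solution moves a fixed distance, its energy crosses one of finitely many levels that depend subanalytically on $\theta$. A recurrence argument, combined with the Marker--Steinhorn theorem \cite{MS}, shows that this can happen only finitely many times.

\subsection{Organization of the paper}
Section \ref{back} contains the tail estimates, the bubbling statement, and the results we quote from real-analytic geometry. Section \ref{proofs} proves \eqref{key0} and the main results. Four auxiliary lemmas are postponed to Section \ref{aux}.

\section{Background material}\label{back}

We write $\|\cdot\|$ for the $L^2(\R^n)$ norm and $\tau_zv=v(\cdot-z)$. We drop $x$ from $g$ and $G$ and denote $s$-derivatives by primes. By (H2) and Cauchy's estimates,
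\begin{equation}\label{gb}
|g(s)|\le Cs^{1+\beta},\qquad|g'(s)|\le Cs^\beta,\qquad|g''(s)|\le Cs^{\beta-1}\qquad\text{for }0<s\le R .
\end{equation}
In particular $g'$ is $\beta$-H\"older on $[0,R]$. Set
\[
Pv=-\dv(A\nabla v)+Vv,\qquad Q(v,w)=\int A\nabla v\cdot\nabla w+Vvw,\qquad\nabla J(v)=Pv-g(v).
\]
The inverse $P^{-1}$ is bounded from $L^2$ to $W^{2,2}$ and from $L^\infty$ to $C^1$. Since $V\ge V_0$, the maximum principle takes the following form: if $w$ is bounded below, $w\ge0$ on a compact set (possibly empty), and $Pw\ge0$ outside that set, then $w\ge0$.

Fix $\chi\in C_c^\infty(B_1)$ with $\chi\ge0$ and $\int\chi=1$, and put $\Phi=P^{-1}\chi>0$. Harnack's inequality for the operator $P-\chi/\Phi$ gives
\begin{equation}\label{harnack}
\Phi(x)\le C_\ell\,\Phi(y)\qquad\text{if }|x-y|\le\ell .
\end{equation}

\begin{proposition}\label{tails}
Assume {\rm(H1)} and {\rm(H2)}.
\begin{enumerate}
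\item $\Phi(x)\le Ce^{-|x|/C}$.
\item For each $\gamma>0$, $P^{-1}(\Phi^{1+\gamma})\le C_\gamma\Phi$.
\item Each bubble $\xi$ satisfies $\Phi/C\le\xi\le C\Phi$, with $C$ depending on $\xi$.
\item In the periodic case, $\Phi(-x)\le C\Phi(x)$ and
\[
\Phi(x-z)\Phi(x-z')\le C\Phi(z-z')\qquad\text{for }x\in\R^n,\ z,z'\in\Z^n .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For small $\kappa>0$ and any unit vector $e$ we have $Pe^{-\kappa x\cdot e}\ge\frac12V_0e^{-\kappa x\cdot e}$. This gives (1) by comparison. For $w>0$, the chain rule and ellipticity give
\begin{equation}\label{power}
Pw^{1+\gamma}\le(1+\gamma)w^\gamma Pw-\gamma V_0w^{1+\gamma}.
\end{equation}
With $w=\Phi$ we get $P(C\Phi-\Phi^{1+\gamma})\ge\gamma V_0\Phi^{1+\gamma}$, which proves (2). With $w=\xi$ and $\gamma=\beta/2$, \eqref{gb} and \eqref{power} show that
\[
P(\xi+\xi^{1+\gamma})\le0\le P(\xi-\xi^{1+\gamma})
\]
outside a large ball. Comparing both functions with multiples of $\Phi$ proves (3).

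In the periodic case $\int\Phi\,\tau_z\chi=\int\chi\,\tau_z\Phi$ for $z\in\Z^n$, because $P$ is self-adjoint. With \eqref{harnack} this yields $\Phi(-x)\le C\Phi(x)$. Now let $y\in\Z^n$. By \eqref{harnack},
\[
\Phi(y-z')\,\tau_y\Phi\le C\tau_{z'}\Phi\qquad\text{on }\overline{B_1(y)} .
\]
Outside this ball the left side solves $Pw=0$ and the right side is a supersolution. So the inequality holds everywhere. Evaluate it at $z$, taking for $y$ a lattice point nearest to $x$.
\end{proof}

The next statement is classical \cite{Li,CZR}. We include a proof under our hypotheses.

\begin{proposition}\label{cc}
In the periodic case, let $v_k\ge0$ be bounded in $W^{1,2}\cap W^{1,\infty}$, with $\|\nabla J(v_k)\|\to0$. Along a subsequence, there are $M\ge0$, bubbles $\xi_1,\dots,\xi_M$ and points $z^i_k\in\Z^n$ such that $|z_k^i-z_k^j|\to\infty$ for $i\neq j$ and
\[
\Big\|v_k-\sum_i\tau_{z^i_k}\xi_i\Big\|_{W^{1,2}}\to0,\qquad J(v_k)\to\sum_iJ(\xi_i).
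\]
\end{proposition}

\begin{proof}
A non-zero locally uniform limit of lattice translates of $v_k$ is a Lipschitz steady state in $L^2$, hence a bubble. Its maximum is at least $\delta_0$, so its $L^2$ norm has a positive lower bound that depends only on $\delta_0$ and the Lipschitz bound.

Suppose some bubbles have been extracted, and put $\eta_k=\sum_i\tau_{z_k^i}\xi_i$ and $\rho_k=v_k-\eta_k$. If $|\rho_k(x_k)|\ge c>0$ along a subsequence, then $|x_k-z^i_k|\to\infty$ for all $i$, and we obtain one more bubble. The $L^2$ bound stops this process after finitely many steps. At that point $\rho_k\to0$ uniformly. We have
\[
P\rho_k=\nabla J(v_k)+[g(v_k)-g(\eta_k)]+\Big[g(\eta_k)-\sum_ig(\tau_{z^i_k}\xi_i)\Big].
\]
The first bracket is bounded by $C(\eta_k^\beta+|\rho_k|^\beta)|\rho_k|$. Since bubbles decay exponentially, both brackets tend to zero in $L^2$. Hence $\rho_k\to0$ in $W^{2,2}$, and the convergence of the energies follows.
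\end{proof}

We use the following results from real-analytic geometry. The first is \L ojasiewicz's inequality \cite{Lo}: if $\Gamma$ is real-analytic near a critical point $0\in\R^d$, there is $\sigma\in(1,2]$ such that
\begin{equation}\label{loj}
|\Gamma(\alpha)-\Gamma(0)|\le C|\nabla\Gamma(\alpha)|^\sigma\qquad\text{for small }\alpha .
\end{equation}

The others are needed only for Theorem \ref{thmqp}. \emph{Definable} means definable in the o-minimal structure $\R_{\rm an}$, that is, globally subanalytic. Semialgebraic sets are definable, as are restrictions of analytic functions to compact cubes. The class is closed under first-order constructions. We refer to \cite{vdD,vdDM} for these facts:
\begin{itemize}
\item a definable family of non-empty sets has a definable selection;
\item a definable family of finite sets has bounded cardinality;
\item a definable function of one variable is $C^1$ outside a finite set;
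\item a definable set is a finite union of locally closed sets, and in $\R$ it is a finite union of points and intervals.
\end{itemize}
Finally, Marker and Steinhorn \cite{MS} proved that all types over an o-minimal expansion of the real field are definable. We use this in the following form.

\begin{theorem}[Marker--Steinhorn]\label{ms}
Let $X\subset\R^p\times\R^q$ be definable, let $(y_\nu)$ be any sequence in $\R^q$, and let $\mathcal U$ be an ultrafilter on $\mathbb N$. Then $\{x\in\R^p:\{\nu:(x,y_\nu)\in X\}\in\mathcal U\}$ is definable.
\end{theorem}

\section{Proof of the main results}\label{proofs}

\subsection{Setup}\label{setup}
Let $\xi$ be a bubble. The operator $P-g'(\xi)$ is self-adjoint and Fredholm. Let $d\ge0$ be the dimension of its kernel. Choose $\psi\in C_c^\infty(\R^n;\R^d)$ such that $v\mapsto\int v\psi$ is an isomorphism from this kernel to $\R^d$. Then, for $v\in W^{1,2}$ and $b\in\R^d$,
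\begin{equation}\label{inj}
Pv-g'(\xi)v=b\cdot\psi\quad\text{and}\quad\int v\psi=0\qquad\Longrightarrow\qquad v=0,\ b=0 .
\end{equation}
Indeed, testing with the kernel gives $b=0$, and then $v=0$ by the choice of $\psi$.

Let $Y$ be the Banach space of continuous functions with finite norm $\sup|v|/\Phi$. The following lemma does not use periodicity.

\begin{lemma}\label{family}
There is an analytic map $\alpha\mapsto(U(\alpha),b(\alpha))\in(Y\cap W^{2,2})\times\R^d$, defined near $0\in\R^d$, with $U(0)=\xi$, $b(0)=0$ and
\begin{equation}\label{Ueq}
\nabla J(U(\alpha))=b(\alpha)\cdot\psi,\qquad\int(U(\alpha)-\xi)\psi=\alpha .
\end{equation}
The function $\Gamma(\alpha)=J(U(\alpha))$ is analytic, and $\nabla\Gamma=b$.
\end{lemma}

\begin{proof}
If $U$ is close to $\xi$ in $Y$, then $|U-\xi|\le r\xi/2$ by Proposition \ref{tails}(3). By (H2) and Cauchy's estimates, the maps $U\mapsto g(U)/\Phi^{1+\beta}$ and $U\mapsto G(U)/\Phi^2$ are then given by convergent power series with values in the bounded continuous functions. By Proposition \ref{tails}(2),
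\begin{equation}\label{Fmap}
\mathcal F(U,b)=\Big(U-P^{-1}[g(U)+b\cdot\psi],\ \int(U-\xi)\psi\Big)
\end{equation}
is analytic from a neighborhood of $(\xi,0)$ in $Y\times\R^d$ into $Y\times\R^d$.

We claim that $Kv=P^{-1}(g'(\xi)v)$ is compact on $Y$. Let $0\le\zeta_R\le1$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. Proposition \ref{tails}(2) with $\gamma=\beta/2$ gives
\[
\|K((1-\zeta_R)v)\|_Y\le C\sup_{|x|\ge R}\Phi^{\beta/2}\,\|v\|_Y .
\]
So it suffices to treat $v\mapsto w=K(\zeta_Rv)$. Here $\|w\|_{C^1}\le C\|v\|_{L^\infty}$. Also $Pw=0$ outside $B_{2R}$, so $\|w\|_Y\le C_R\sup_{B_{2R}}|w|$ by the maximum principle. The Arzel\`a--Ascoli theorem proves the claim.

Thus $D\mathcal F(\xi,0)$ is a compact perturbation of the identity. It is injective by \eqref{inj}, hence invertible. The analytic inverse function theorem solves $\mathcal F(U,b)=(0,\alpha)$. The identity $U=P^{-1}[g(U)+b\cdot\psi]$ shows that $U$ is also analytic into $W^{2,2}$, so $\Gamma$ is analytic. Finally, \eqref{Ueq} gives $\partial_k\Gamma=b\cdot\int\psi\,\partial_{\alpha_k}U=b_k$.
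\end{proof}

Until Section \ref{secqp} the medium is periodic. Fix bubbles $\xi_1,\dots,\xi_M$ and apply Lemma \ref{family} to each. Given $z^1,\dots,z^M\in\Z^n$ and small $\alpha=(\alpha_1,\dots,\alpha_M)$, let $U_i$ and $\psi_i$ be the translates by $z^i$ of the functions $U(\alpha_i)$ and $\psi$ attached to $\xi_i$. Let $b_i$ be the corresponding multiplier, and set
\[
\eta=\sum_iU_i,\qquad\Gamma(\alpha)=\sum_iJ(U_i),\qquad\Phi_i=\tau_{z^i}\Phi,\qquad I=\sum_{i<j}\Phi(z^i-z^j).
\]
By periodicity $\Gamma$ does not depend on the $z^i$, and $\nabla\Gamma=b=(b_1,\dots,b_M)$. We have
\begin{equation}\label{Ub}
\Phi_i/C\le U_i\le C\Phi_i,\qquad|\nabla_{\alpha}U_i|\le C\Phi_i,\qquad|PU_i|\le C\Phi_i^{1+\beta}.
\end{equation}
Let $H(x)$ and $h(x)$ be the largest and second largest of $\Phi_1(x),\dots,\Phi_M(x)$, with $h=0$ if $M=1$. All constants below are independent of the points $z^i$.

\subsection{The energy inequality near $M$ bubbles}

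\begin{theorem}\label{ineq}
Given $R>0$ and bubbles $\xi_1,\dots,\xi_M$, $M\ge0$, there are $\delta,C>0$ and $\sigma\in(1,2]$ with the following property. Suppose that $z^i\in\Z^n$ satisfy $|z^i-z^j|\ge1/\delta$ for $i\neq j$, and that $v\in W^{2,2}$ satisfies
\[
v\ge0,\qquad\|v\|_{W^{1,\infty}}\le R,\qquad\Big\|v-\sum_i\tau_{z^i}\xi_i\Big\|\le\delta .
\]
Then
\begin{equation}\label{key}
J(v)-\sum_iJ(\xi_i)+\frac IC\le C\|\nabla J(v)\|^\sigma .
\end{equation}
If $\Gamma$ is constant, one can take $\sigma=2$.
\end{theorem}

\begin{proof}
\noindent{\it Preliminary reductions.} Put $D=\|\nabla J(v)\|$. We have $Q(v,v)\le D\|v\|+\int vg(v)$. This gives $J(v)\le C(1+D)$, so we may assume $D\le1$. By interpolation with the Lipschitz bound, $v-\sum_i\tau_{z^i}\xi_i$ is uniformly small when $\delta$ is small. If $M=0$, the same inequality then gives $\|v\|_{W^{1,2}}\le CD$, and so $J(v)\le CD^2$. Assume from now on that $M\ge1$.

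Choose $\alpha_i=\int(v-\tau_{z^i}\xi_i)\psi_i$ and put $\rho=v-\eta$. Then $|\alpha|$, $I$ and $\|\rho\|_{L^\infty}$ tend to zero with $\delta$. By \eqref{Ueq} and \eqref{harnack},
\begin{equation}\label{orth}
\int\rho\,\psi_i=-\sum_{j\ne i}\int U_j\psi_i=O(I).
\end{equation}
Moreover
\begin{equation}\label{rhoeq}
\nabla J(v)=P\rho-q\rho+\sum_jb_j\cdot\psi_j-E,
\end{equation}
where $q=\int_0^1g'(\eta+s\rho)\,ds$ and $E=g(\eta)-\sum_jg(U_j)$.

\medskip
\noindent{\it Step 1: the remainder.} We have
\[
\Big|q-\sum_ig'(\tau_{z^i}\xi_i)\Big|\le C(|\rho|+|\alpha|+h)^\beta,
\]
which is uniformly small by \eqref{i2}. So Lemma \ref{linear} applies to \eqref{rhoeq}. Using \eqref{orth} and the bounds \eqref{i1}, \eqref{i2} for $E$, we obtain
\begin{equation}\label{rhob}
\|\rho\|_{W^{1,2}}^2\le C\big(D^2+I^{1+\beta/4}\big).
\end{equation}

\medskip
\noindent{\it Step 2: the multipliers.} The exponent in \eqref{loj} may be arbitrarily close to $1$, so the bound on $b$ given by Lemma \ref{linear} is too weak. We show that
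\begin{equation}\label{bb}
|b|\le C(D+I).
\end{equation}
Let $Z$ be the derivative of $U_i$ with respect to the $k$-th component of $\alpha_i$. Differentiating \eqref{Ueq}, we see that $PZ-g'(U_i)Z$ is a combination of the components of $\psi_i$ with bounded coefficients, and that $b_i\cdot\int Z\psi_i=b_{i,k}$. Also $\int Z\psi_j=O(I)$ for $j\ne i$. Testing \eqref{rhoeq} with $Z$ and using \eqref{orth} gives
\[
|b_{i,k}|\le C(D+I)+C\int|E|\Phi_i+C\int|g'(\eta)-g'(U_i)|\,\Phi_i|\rho|+C\int|q-g'(\eta)|\,\Phi_i|\rho| .
\]
By \eqref{i1} and \eqref{i2}, the first integral is at most $CI$ and the second is at most $C(I^{1+\beta/4}+\|\rho\|^2)$.

For the third we use $|q-g'(\eta)|\le C|\rho|/\eta$. Where $|\rho|\le\eta/2$, this follows from the bound on $g''$. Elsewhere it follows from the boundedness of $g'$. Since $\Phi_i\le C\eta$, the third integral is at most $C\|\rho\|^2$. Now \eqref{bb} follows from \eqref{rhob}.

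\medskip
\noindent{\it Step 3: conclusion.} Taylor expansion of $J$ at $v$ gives $J(v)\le J(\eta)+D\|\rho\|+C\|\rho\|_{W^{1,2}}^2$. By \eqref{i3}, $J(\eta)\le\Gamma(\alpha)-I/C$. By \eqref{loj} and \eqref{bb},
\[
\Gamma(\alpha)\le\sum_iJ(\xi_i)+C(D+I)^\sigma .
\]
Combining these three bounds with \eqref{rhob}, we find
\[
J(v)-\sum_iJ(\xi_i)+\frac IC\le C\big(D^\sigma+I^\sigma+I^{1+\beta/4}\big).
\]
For small $\delta$ the last two terms are absorbed on the left.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
\noindent{\it Step 1: reduction to finite energy.} The function $u$ solves a linear parabolic equation with bounded potential. By the Gaussian upper bound for the heat kernel, $u(t)$ tends to zero at infinity for $t>0$. After a shift of time we may assume that $u_0$ does too.

Let $w$ be the solution with datum $\min\{u_0,\delta_0\}$, and put $v=u-w$. By comparison,
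\[
0\le w\le\delta_0e^{-V_0t/2},\qquad0\le v\le u .
\]
The function $v$ also solves a linear equation with bounded potential, and its datum has compact support. Comparison with the functions $Ce^{Ct-x\cdot e}$, $|e|=1$, gives $v\le C\min\{1,e^{Ct-|x|}\}$. Hence
\begin{equation}\label{poly}
\|v(t)\|^2\le C(1+t)^n .
\end{equation}
For $t\ge1$, $v(t)$ belongs to $W^{2,2}$ and is bounded in $W^{1,\infty}$. It satisfies
\[
\partial_tv=-\nabla J(v)+\mathcal R,\qquad\mathcal R=g(v+w)-g(w)-g(v).
\]
Since $|\mathcal R|\le Cw^\beta v$, we have $\|\mathcal R(t)\|\le\e(t):=Ce^{-\kappa t}$ for some $\kappa>0$. As is usual for forced gradient flows (see \cite{CJ}), we modify the energy. Put
\[
D(t)=\|\nabla J(v(t))\|,\qquad\mathcal L(t)=J(v(t))+\int_t^\infty\e^2 .
\]
Then
\begin{equation}\label{diss}
\mathcal L'\le-D^2+D\e-\e^2\le-\tfrac14(D+\e)^2,\qquad\|\partial_tv\|\le D+\e .
\end{equation}
In particular $J(v(t))$ is bounded above for $t\geq1$.

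\medskip
\noindent{\it Step 2: bubbling along one sequence.} Suppose \eqref{spread} fails. Then $|\{v(t_k)>\delta_0\}|$ is bounded along some sequence $t_k\to\infty$. By the choice of $\delta_0$,
\[
J(v)\ge\tfrac14Q(v,v)-C|\{v>\delta_0\}| .
\]
So $v(t_k)$ is bounded in $L^2$, and $\mathcal L$ decreases strictly to a finite limit $c$. By \eqref{diss}, $D$ and $\|\partial_tv\|$ belong to $L^2(1,\infty)$. Moving each $t_k$ by at most $1$, we may also assume $D(t_k)\to0$. The sequence $v(t_k)$ remains bounded in $L^2$, and hence in $W^{1,2}$. Proposition \ref{cc} provides $\xi_i$ and $z_k^i$, with $c=\sum_iJ(\xi_i)$.

\medskip
\noindent{\it Step 3: trapping.} Let $\delta$ and $\sigma$ be given by Theorem \ref{ineq} for these bubbles. Take $k$ so large that the points $z^i_k$ are $1/\delta$ apart and $v(t_k)$ is within $\delta/3$ of $\sum_i\tau_{z^i_k}\xi_i$ in $L^2$. For $t\ge t_k$, as long as $v(t)$ stays within $\delta$ of this fixed sum, \eqref{key} gives $0<\mathcal L-c\le C(D+\e)^\sigma$. With \eqref{diss} this yields
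\begin{equation}\label{simon}
\|\partial_tv\|\le-C\frac d{dt}(\mathcal L-c)^{1-1/\sigma},\qquad\mathcal L'\le-\frac1C(\mathcal L-c)^{2/\sigma}.
\end{equation}
The constants do not depend on $k$, and $\mathcal L(t_k)\to c$. So for large $k$ the first inequality bounds the length of this part of the orbit by $\delta/3$. Therefore $v$ never leaves the neighborhood, and \eqref{simon} holds for all $t\ge t_k$.

It follows that $v(t)$ converges in $L^2$ to some $\xi$, which is zero or a bubble, and
\[
\|v(t)-\xi\|\le C(\mathcal L(t)-c)^{1-1/\sigma}.
\]
By the second inequality in \eqref{simon}, the right side decays like a power of $t$ if $\sigma<2$, and exponentially if $\sigma=2$. Schauder estimates bound $u(t)$ and $w(t)$ in $C^{2,\gamma}$ for some $\gamma>0$, so interpolation gives \eqref{conv}. If $u_0\in L^2$, then $w$ also decays exponentially in $L^2$, and parabolic regularity gives the bound in $W^{2,2}$.

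\medskip
\noindent{\it Step 4: the exponential cases in Remark \ref{rate}.} We may repeat Step 3 with $\xi$ as the only bubble, or with $M=0$ if $\xi=0$. It suffices to check that $\Gamma$ is constant. This is trivial if $d=0$. Suppose the equation is translation invariant and the kernel is spanned by the $\partial_j\xi$. Interior estimates give $|\nabla\xi|\le C\Phi$, so $y\mapsto\tau_y\xi$ is continuous in $Y$. The map $y\mapsto\int(\tau_y\xi-\xi)\psi$ is a local diffeomorphism. By local uniqueness in the inverse function theorem, every $U(\alpha)$ is a translate of $\xi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For each $t_0>0$, all global non-negative solutions satisfy a common bound
\begin{equation}\label{univ}
u\le C(t_0)\qquad\text{on }[t_0,\infty)\times\R^n .
\end{equation}
This is the rescaling argument of \cite{PQS}. If \eqref{univ} failed, their doubling lemma and parabolic rescaling would give a bounded non-trivial non-negative solution on $\R\times\R^n$ of $\partial_tu=\dv(A_0\nabla u)+a_0u^{p_L}$, with constant $A_0$ and $a_0>0$. After a linear change of variables, this contradicts Quittner's theorem \cite{Qu} that $\partial_tu=\Delta u+u^p$ has no positive entire solution when $p>1$ and $(n-2)p<n+2$.

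Let $u$ be global and let $v$ be as in Step 1 above. Since $sg(s)\ge(p_1+1)G(s)$ and $J(v)$ is bounded above,
\[
\frac12\frac d{dt}\|v\|^2\ge\frac{p_1-1}2Q(v,v)-(p_1+1)J(v)-\e\|v\|\ge\frac1C\|v\|^2-C .
\]
If $\|v\|$ were unbounded, it would grow exponentially, contradicting \eqref{poly}. So $\|v\|$ is bounded. Since $w\to0$ uniformly, \eqref{spread} fails and \eqref{conv} holds.

By comparison, continuous dependence and the stability of zero, the values $\lambda\ge0$ for which the solution $u_\lambda$ with datum $\lambda u_0$ tends to zero form an interval $[0,\lambda_*)$ with $\lambda_*>0$. Since $u_\lambda(1)\ge\lambda e^{-P}u_0$, \eqref{univ} gives $\lambda_*<\infty$. By \eqref{univ} and continuous dependence, $u_{\lambda_*}$ is global. It does not tend to zero, so it converges to a bubble $\xi$.

For $\lambda>\lambda_*$, the function $(\lambda/\lambda_*)u_{\lambda_*}$ is a subsolution. If $u_\lambda$ were global, it would therefore converge to a bubble $\tilde\xi>\xi$. This is impossible, because $g(s)/s$ is strictly increasing and
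\[
0=\int\xi P\tilde\xi-\tilde\xi P\xi=\int\xi\tilde\xi\Big(\frac{g(\tilde\xi)}{\tilde\xi}-\frac{g(\xi)}\xi\Big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmqp}}\label{secqp}
For $\theta\in\T^N$, let $V_\theta$, $g_\theta$ and $J_\theta$ correspond to the coefficients of \eqref{qp} evaluated at $\theta+\Omega x$. Thus $J_{\Omega z}(v(\cdot+z))=J_0(v)$. We first replace $J_\theta$ locally by an analytic function of finitely many variables.

\begin{lemma}\label{model}
Let $\xi$ be a bubble for the phase $\theta_*$, and let $R>0$. There are $\delta,C>0$, a closed cube $\Theta$ centered at $\theta_*$, a closed cube $B\subset\R^{d+2}$, and a function $\Gamma$ analytic near $B\times\Theta$, with the following property. If $\theta\in\Theta$ and $v\ge0$ satisfy
\[
\|v\|_{W^{1,\infty}}\le R,\qquad\|v-\xi\|\le\delta,\qquad\|\nabla J_\theta(v)\|\le\delta,
\]
then there is $y\in B$ with $\Gamma(y,\theta)=J_\theta(v)$ and $|\nabla_y\Gamma(y,\theta)|\le C\|\nabla J_\theta(v)\|$.
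\end{lemma}

\begin{proof}
The coefficients are analytic functions of $\theta$ with values in $C_b(\R^n)$. In \eqref{Fmap}, take $P=-\Delta+V_{\theta_*}$ and replace $g(U)$ by $g_\theta(U)+(V_{\theta_*}-V_\theta)U$. If $V$ is constant, the resulting map is jointly analytic in $(U,b,\theta)$ on the same space $Y$.

If the $p_l$ are integers, we regard $g_\theta$ as a polynomial on $\R$ and replace $Y$ by the Banach algebra $L^2\cap C_b$. Analyticity is then clear. The operator $K$ is still compact. Indeed, $K(\zeta_R\,\cdot)$ maps $L^2\cap C_b$ compactly into $Y$, which embeds in $L^2\cap C_b$, and $K((1-\zeta_R)\,\cdot)$ has norm at most $C\sup_{|x|\ge R}\xi^\beta$.

In both cases we obtain analytic $U(\alpha,\theta)$ and $b(\alpha,\theta)$ that solve \eqref{Ueq} for $J_\theta$. The function $\Gamma_0=J_\theta(U)$ is analytic and $\nabla_\alpha\Gamma_0=b$. Put
\[
\alpha=\int(v-\xi)\psi,\qquad\rho=v-U(\alpha,\theta),\qquad D=\|\nabla J_\theta(v)\| .
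\]
Then $\int\rho\psi=0$ and $\nabla J_\theta(v)=P\rho-q\rho+b\cdot\psi$, with $q$ uniformly close to $g'_{\theta_*}(\xi)$ when $\delta$ and $\Theta$ are small. Lemma \ref{linear} gives $\|\rho\|_{W^{1,2}}+|b|\le CD$. Hence $|J_\theta(v)-\Gamma_0(\alpha,\theta)|\le CD^2$. Now set $y=(\alpha,s_1,s_2)$ and $\Gamma(y,\theta)=\Gamma_0(\alpha,\theta)+s_1^2-s_2^2$, and choose $s_1,s_2=O(D)$ so that $\Gamma(y,\theta)=J_\theta(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmqp}]
We may take $x(t)\in\Z^n$. The energy $J=J_0$ is bounded below along the orbit, so $\int_1^\infty\|\partial_tu\|^2<\infty$. Since $\partial_tu$ solves a linear equation with bounded potential, $\|\partial_tu(t)\|\le C\|\partial_tu(s)\|$ for $t-1\le s\le t$. Thus $\|\partial_tu(t)\|\to0$.

If $\liminf\|u(t)\|=0$, then $u\le\delta_0$ at some time, and $u$ tends to zero. So assume that $\|u(t)\|\ge c_0>0$ for large $t$. The limit points of $(\Omega x(t),u(t,\cdot+x(t)))$ in $\T^N\times L^2$ form a compact set of pairs $(\theta_*,\xi)$ as in Lemma \ref{model}. Cover it by finitely many sets $\operatorname{int}\Theta_j\times\{\|v-\xi_j\|<\delta_j/2\}$ given by that lemma, with functions $\Gamma_j$ and a common constant $C$.

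Suppose that $u(t)$ does not converge in $L^2$. Then there are $r>0$, smaller than $c_0$ and all $\delta_j/2$, and times $t_k\uparrow\infty$ such that $\|u(t)-u(t_k)\|\le r$ on $[t_k,t_{k+1}]$, with equality at $t_{k+1}$. The differences $x(t_{k+1})-x(t_k)$ are bounded. Otherwise compactness would give $\int u(t_k)u(t_{k+1})\to0$ along a subsequence, which is incompatible with $r<c_0$. So the phases $\theta_k=\Omega x(t_k)$ have increments in a finite set.

For each large $k$ there is $j$ such that Lemma \ref{model} for $\Gamma_j$ applies to $\theta_k$ and $u(t,\cdot+x(t_k))$ for all $t\in[t_k,t_{k+1}]$. Let $\mu_j$ be associated with $\Gamma_j$ as in Lemma \ref{talweg}. Then $\mu_j(\theta_k,J(u(t)))\le C\|\partial_tu(t)\|$. Also $\partial_tu(t)\neq0$, since $u$ does not converge. Changing variables by $e=J(u(t))$, we obtain
\[
r\le\int_{t_k}^{t_{k+1}}\|\partial_tu\|\,dt\le C\int_{J(u(t_{k+1}))}^{J(u(t_k))}\frac{de}{\mu_j(\theta_k,e)} .
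\]
Apply Lemma \ref{talweg} to each $\Gamma_j$ with $\ell=r/(2C)$, and let $S\subset\T^N\times\R$ be the union of the resulting sets. For each large $k$ there must be $e_k$ with
\[
(\theta_k,e_k)\in S,\qquad J(u(t_{k+1}))<e_k<J(u(t_k)).
\]
The sequence $e_k$ is strictly decreasing, which contradicts Lemma \ref{descent}. So $u(t)$ converges in $L^2$. Parabolic regularity gives convergence in $W^{2,2}\cap C^2$ to a steady state.
\end{proof}

\section{Interaction estimates and auxiliary lemmas}\label{aux}

The first lemma shows that distant positive bubbles attract, whatever the sign of $g$. We use the notation of Section \ref{setup}, together with $E=g(\eta)-\sum_jg(U_j)$.

\begin{lemma}\label{inter}
If $|\alpha|$ and $I$ are small enough, then for every $i$
\begin{gather}
|E|+|g'(\eta)-g'(U_i)|\,\Phi_i\le CH^\beta h,\label{i1}\\
h\le CI^{1/2},\qquad\int H^{1+\beta}h\le CI,\qquad\|H^\beta h\|^2\le C\int Hh^{1+\beta}\le CI^{1+\beta/4},\label{i2}\\
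J(\eta)\le\Gamma(\alpha)-I/C.\label{i3}
\end{gather}
\end{lemma}

\begin{proof}
At a given point, let $k$ be an index with $\Phi_k=H$. By \eqref{Ub}, $U_k$ and $\eta$ are comparable to $H$, and $\eta-U_k\le Ch$. The bound on $E$ follows from \eqref{gb}. For the second term in \eqref{i1}, use $|g''|\le CH^{\beta-1}$ on $[U_k,\eta]$ if $i=k$. If $i\ne k$, use $|g'|\le CH^\beta$ and $\Phi_i\le h$. Expanding $G$ at $U_k$ also gives
\begin{equation}\label{Gexp}
\Big|G(\eta)-\sum_iG(U_i)-\sum_{i\ne j}g(U_i)U_j\Big|\le C(H^\beta h^2+Hh^{1+\beta})\le CHh^{1+\beta}.
\end{equation}

Proposition \ref{tails}(4) gives $h^2\le Hh\le CI$. Hence
\[
H^{1+\beta}h\le CIH^\beta,\qquad H^{2\beta}h^2\le CHh^{1+\beta}\le CI^{1+\beta/4}H^{\beta/2}.
\]
Since $\int H^\gamma\le M\int\Phi^\gamma<\infty$ for $\gamma>0$, this proves \eqref{i2}.

By \eqref{Ueq}, $\int g(U_i)U_j=Q(U_i,U_j)+O(|b|I)$ for $i\neq j$. Together with \eqref{Gexp} this gives
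\begin{equation}\label{Jexp}
J(\eta)-\Gamma(\alpha)=-\sum_{i<j}Q(U_i,U_j)+O\big(|b|I+I^{1+\beta/4}\big).
\end{equation}
It remains to bound $Q(U_i,U_j)$ from below. Fix $c>0$ with $U_i\ge2c\,\Phi_i$, and put
\[
v=U_i-c\,\Phi_i,\qquad w=U_j,\qquad m=\min\{v,w\}.
\]
We have $v=m+(v-w)_+$ and $w=m+(w-v)_+$, and the two positive parts are $Q$-orthogonal. Therefore
\[
Q(v,w)=Q(m,m)+\int(w-v)_+Pv+\int(v-w)_+Pw .
\]
On $\{w>v\}$ we have $\Phi_i\le C\Phi_j$, and so $\Phi_i\le Ch$. Since $|Pv|\le C\Phi_i^{1+\beta}$, the first integrand is bounded in absolute value by $CHh^{1+\beta}$. The same holds for the second. As $Q(m,m)\ge0$, we get $Q(v,w)\ge-CI^{1+\beta/4}$. Consequently
\[
Q(U_i,U_j)=c\int U_j\,\tau_{z^i}\chi+Q(v,w)\ge\frac1C\Phi(z^i-z^j)-CI^{1+\beta/4}.
\]
Inserting this in \eqref{Jexp} proves \eqref{i3}.
\end{proof}

The next lemma is a standard linear estimate for well-separated bubbles.

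\begin{lemma}\label{linear}
There are $\delta,C>0$ with the following property. If $|z^i-z^j|\ge1/\delta$ for $i\ne j$ and $\|q-\sum_ig'(\tau_{z^i}\xi_i)\|_{L^\infty}\le\delta$, then for all $\rho\in W^{2,2}$ and all $b$,
\[
\|\rho\|_{W^{1,2}}+|b|\le C\Big\|P\rho-q\rho+\sum_ib_i\cdot\psi_i\Big\|+C\sum_i\Big|\int\rho\,\psi_i\Big| .
\]
If $M=1$ and $z^1=0$, periodicity is not needed.
\end{lemma}

\begin{proof}
Otherwise there are $\delta_k\to0$ and corresponding $z^i_k,q_k,\rho_k,b_k$ for which the left side equals $1$ and the terms on the right tend to zero. Along a subsequence, $b_k$ converges and each $\rho_k(\cdot+z_k^i)$ converges weakly in $W^{1,2}$. By \eqref{inj}, all these limits vanish. Since $g'(\xi_i)$ tends to zero at infinity, Rellich's theorem gives $\int q_k\rho_k^2\to0$. Testing with $\rho_k$ then gives $Q(\rho_k,\rho_k)\to0$, a contradiction.
\end{proof}

The last two lemmas concern definable sets. The first is a version with parameters of Kurdyka's argument \cite{Ku}, which follows the curve on which the gradient is smallest.

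\begin{lemma}\label{talweg}
Let $\Gamma$ be analytic near a product $B\times\Theta$ of closed cubes, and set
\[
\mu(\theta,e)=\min\{|\nabla_y\Gamma(y,\theta)|:y\in B,\ \Gamma(y,\theta)=e\},
\]
with $\min\emptyset=\infty$. For every $\ell>0$ there is a definable set $S\subset\Theta\times\R$ with finite fibers $S_\theta$ such that $\int_{e'}^{e''}de/\mu(\theta,e)\le\ell$ whenever $(e',e'')\cap S_\theta=\emptyset$.
\end{lemma}

\begin{proof}
For $e$ in the compact interval $\Gamma(B,\theta)$, choose a minimizer $\gamma_\theta(e)$, definably in $(\theta,e)$. Partition $B$ into finitely many boxes, each with side lengths adding up to at most $\ell$. Call an interior point of $\Gamma(B,\theta)$ regular if it has a neighborhood on which $\gamma_\theta$ is $C^1$, stays in one box, and has each component of $\gamma_\theta'$ positive, negative or zero throughout. Let $S_\theta$ consist of the remaining points of $\Gamma(B,\theta)$. Then $S$ is definable and has finite fibers.

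An interval $(e',e'')$ that avoids $S_\theta$ either misses $\Gamma(B,\theta)$ or consists of regular points. In the first case the integral is zero. In the second, $\gamma_\theta$ has monotone components and stays in one box, so its length is at most $\ell$. Differentiating $\Gamma(\gamma_\theta(e),\theta)=e$ gives $1\le\mu(\theta,e)|\gamma_\theta'(e)|$, and the claim follows.
\end{proof}

We identify $\T^N$ with $[0,1)^N$, so that addition is definable.

\begin{lemma}\label{descent}
Let $S\subset\T^N\times\R$ be definable with finite fibers over $\T^N$. There is no infinite sequence $(\theta_k,e_k)\in S$ such that $e_k$ is strictly decreasing and the increments $\theta_{k+1}-\theta_k$ lie in a finite set.
\end{lemma}

\begin{proof}
Suppose there is one. The fibers have bounded cardinality, so $S$ is covered by the graphs of definable functions $f_1,\dots,f_m:\T^N\to\R$. Write $e_k=f_{j_k}(\theta_k)$, and set
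\[
\omega_k=(\theta_k,j_k)\in X:=\T^N\times\{1,\dots,m\}.
\]
Consider the two-sided sequences that are pointwise limits of $(\omega_{k_\nu+l})_{l\in\Z}$ for some $k_\nu\to\infty$. They form a non-empty compact shift-invariant subset of $X^\Z$. Choose $(\bar\omega_l)=(\bar\theta_l,\bar\jmath_l)$ in a minimal subset, together with a corresponding sequence $k_\nu$. In a compact minimal set, the forward and backward orbits of each point are both dense. Hence $\{\bar\omega_l:l>0\}$ and $\{\bar\omega_l:l<0\}$ have the same closure $X_0$ in $X$.

Put $y_\nu=\theta_{k_\nu}-\bar\theta_0$. For fixed $l$, the differences $\theta_{k_\nu+l}-\theta_{k_\nu}$ lie in a finite set and converge, so they are eventually constant. Thus for large $\nu$,
\[
e_{k_\nu+l}=f_{\bar\jmath_l}(\bar\theta_l+y_\nu).
\]
Fix a non-principal ultrafilter $\mathcal U$. By Theorem \ref{ms}, the set
\[
W=\big\{(\theta,j)\in X:\{\nu:f_j(\theta+y_\nu)<e_{k_\nu}\}\in\mathcal U\big\}
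\]
is definable. Since $e_k$ is strictly decreasing, $W$ contains $\bar\omega_l$ for every $l>0$ and for no $l<0$. So both $W\cap X_0$ and its complement are dense in $X_0$. In other words, the boundary of $W\cap X_0$ relative to $X_0$ is all of $X_0$.

On the other hand, cutting the torus into boxes of side $1/2$ shows that $W$ is a finite union of locally closed subsets of $X$. Hence $W\cap X_0$ is a finite Boolean combination of open subsets of $X_0$. The boundary of an open set is nowhere dense, and this property is preserved by finite Boolean combinations. Since $X_0\ne\emptyset$, we have a contradiction.
\end{proof}

\end{document}
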